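# The domains of the Brownian web noise, and black noise in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ellis and Feldheim proved that the Brownian web is a black noise indexed by planar rectangles. We determine exactly which sets can replace the rectangles. The web is recovered from its restrictions to the interior and the exterior of a set if and only if the boundary has zero capacity for the kernel $1/(|t|+x^2)$. Up to constants, this capacity also measures the information lost when a compact set is erased. We then construct an isometry-invariant black noise over $\mathbb R^d$ for every $d$. These results address all three open problems of Ellis and Feldheim.

## 1. Introduction

All σ-fields contain the null sets. We write $\mathcal A\otimes\mathcal B$ for $\mathcal A\vee\mathcal B$ when $\mathcal A$ and $\mathcal B$ are independent.

A *noise over $\mathbb R^d$* consists of a probability space $(\Omega,\mathcal F,\mathbb P)$, σ-fields $\mathcal F_R$ indexed by open, possibly unbounded, boxes, and a measurable measure-preserving action of $\mathbb R^d$, such that:

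- $\mathcal F_{\mathbb R^d}=\mathcal F$;
- translation by $h$ sends $\mathcal F_R$ to $\mathcal F_{R+h}$;
- $\mathcal F_{R''}=\mathcal F_R\otimes\mathcal F_{R'}$ whenever a hyperplane cuts $R''$ into boxes $R$ and $R'$.

The *first chaos* consists of the $f\in L^2$ such that $f=\sum_S\mathbb E[f\mid\mathcal F_S]$ for every partition of $\mathbb R^d$ into cells $S$ by a finite grid. The noise is *black* if $\mathcal F$ is nontrivial and the first chaos is $\{0\}$.

The *Brownian web* is a family of continuous paths $\pi_z:[s,\infty)\to\mathbb R$, indexed by starting points $z=(s,x)\in\mathbb R^2$, whose finite subfamilies are coalescing standard Brownian motions. Time is the first coordinate. For open $U\subset\mathbb R^2$, let $\mathcal F_U$ be generated by the paths $\pi_z$, $z\in U$, each stopped when its graph leaves $U$. Put $\mathcal F=\mathcal F_{\mathbb R^2}$.

### 1.1 Previous results

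**Theorem EF** (Ellis and Feldheim [EF]). *The σ-fields $\mathcal F_R$ of the Brownian web, with $R$ ranging over open rectangles, form a black noise over $\mathbb R^2$.*

Blackness in the time variable is due to Tsirelson [T1]. The main step of [EF] is to recover the web from the two sides of the line $\mathbb R\times\{0\}$. That paper poses three problems.

1. To what class of domains can the noise be extended?
2. Give an explicit domain to which it cannot be extended.
3. Find more planar black noises, and one in dimension three or higher.

Tsirelson [T2, Theorem 1.5] proved that no nonclassical noise extends to a complete Boolean algebra, so some restriction on the domains is needed. The difficulty of identifying the right domains is discussed in [T2, §1.6] and [SSS, §7.3.1]. I know of no earlier geometric criterion for the web.

Tsirelson and Vershik [TV] constructed the first black noise over $\mathbb R$. The known examples over $\mathbb R^2$ are critical percolation (Schramm and Smirnov [SS]), the Brownian web, and the directed landscape (Ganguly, Ginsburg and Himwich [GGH], extending [HP]). To my knowledge, no black noise over $\mathbb R^d$ with $d\ge3$ was known.

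### 1.2 New results

For finite measures on $\mathbb R^2$, put
$$
k(t,x)=\frac1{|t|+x^2},\qquad \mathcal E(\mu,\nu)=\iint k(z-z')\,\mu(dz)\,\nu(dz'),\qquad \mathcal E(\mu)=\mathcal E(\mu,\mu).
$$
For compact $K$, let $\operatorname{Cap}(K)$ be the supremum of $1/\mathcal E(\mu)$ over probability measures on $K$, with $\operatorname{Cap}(\emptyset)=0$. Call a Borel set *polar* if all its compact subsets have capacity zero. Equivalently, it is null for every finite measure of finite energy. Countable unions of polar sets are therefore polar.

**Theorem 1.** *For all open $U,V\subset\mathbb R^2$,*
$$
\mathcal F_U\subset\mathcal F_V\quad\Longleftrightarrow\quad U\setminus V\text{ is polar}.
$$
*In particular:*

*(a) For closed $K$, we have $\mathcal F_{K^c}=\mathcal F$ if and only if $K$ is polar.*

*(b) For any $A\subset\mathbb R^2$, we have $\mathcal F_{\operatorname{int}A}\otimes\mathcal F_{\operatorname{int}(A^c)}=\mathcal F$ if and only if $\partial A$ is polar.*

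*(c) The sets with polar boundary form a translation-invariant Boolean algebra $\mathfrak B$ containing the rectangles. For disjoint $A,B\in\mathfrak B$, we have $\mathcal F_{\operatorname{int}(A\cup B)}=\mathcal F_{\operatorname{int}A}\otimes\mathcal F_{\operatorname{int}B}$.*

Allowing more partitions can only shrink the first chaos. So the web is a black noise over $\mathfrak B$, and by (b) no further set can be added with these σ-fields.

The criterion comes from a two-sided estimate.

**Theorem 2.** *Let $0<a<b<T$ and $M>0$. There are constants $0<c<C<\infty$ such that every compact $K\subset[a,b]\times[-M,M]$ satisfies*
$$
c\operatorname{Cap}(K)\le \mathbb E\operatorname{Var}\big(\pi_{0,0}(T)\mid\mathcal F_{K^c}\big)\le C\operatorname{Cap}(K).
$$

Below, the graph of $g$ is $\{(t,g(t)):t\in\mathbb R\}$. Length and dimension are Euclidean Hausdorff length and dimension.

**Proposition 3.**

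*(i) Closed sets of σ-finite length are polar. So are graphs of locally $\frac12$-Hölder functions.*

*(ii) Closed sets of dimension greater than $3/2$ are not polar.*

*(iii) For compact $F\subset\mathbb R$, the set $\mathbb R\times F$ is polar if and only if $F$ has logarithmic capacity zero.*

*(iv) For $0<\alpha<1$, the graph of $W_\alpha(t)=\sum_{n\ge0}2^{-\alpha n}\cos(2\pi2^nt)$ is polar if and only if $\alpha\ge\frac12$. For $\alpha=\frac12$ it has dimension $3/2$.*

*(v) Some continuous function has a nonpolar graph of dimension $1$.*

*(vi) Let $g$ be continuous with nonpolar graph, and put $D^\pm=\{(t,x):\pm(x-g(t))>0\}$. Let $\mathcal A^\pm$ be any σ-fields such that $\mathcal A^\pm\subset\mathcal F_A$ whenever $A$ is a finite union of open rectangles containing $\overline{D^\pm}$. Then $\mathcal A^+\vee\mathcal A^-\ne\mathcal F$.*

Thus the thresholds $1$ and $3/2$ are both sharp. Dimension does not decide recoverability, as Ellis and Feldheim expected. By (iv) and (vi), the noise cannot be extended to the explicit domain $\{x>W_{1/3}(t)\}$, whatever σ-field is assigned to it.

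**Theorem 4.** *For every $d\ge1$ there is a black noise over $\mathbb R^d$ that is invariant under all Euclidean isometries. Its σ-fields $\mathcal G_U$ are defined for all open $U$ and satisfy:*

- *$\mathcal G_{U\cup V}=\mathcal G_U\otimes\mathcal G_V$ for disjoint open $U,V$;*
- *$\mathcal G_{U\setminus K}=\mathcal G_U$ for every closed $K$ of Hausdorff dimension less than $d$.*

Theorem EF is an input to Theorems 1 and 2. Theorem 1 concerns the natural σ-fields $\mathcal F_U$; it does not describe the abstract noise-type completion of [T2]. The proof of Theorem 4 is independent of the rest. As in [TV], the noise is a subsequential limit, and uniqueness is not claimed.

## 2. The σ-fields of open sets

Write $P_U=\mathbb E[\,\cdot\mid\mathcal F_U]$. The subscripts $<t$ and $>t$ refer to the open half-planes before and after time $t$.

The map $z\mapsto\pi_z$ is continuous in probability, with paths extended as constants before their starting times. This has three consequences. Countably many paths generate $\mathcal F$, so we may work on a standard probability space. Translations act strongly continuously on $L^2$. Finally, $\pi_{t,y}$ is $\mathcal F_{>t}$-measurable.

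To restart paths at random positions, define
$$
\pi_{t,y+}=\inf_{q\in\mathbb Q,\ q>y}\pi_{t,q}.
$$
This is jointly measurable in $y$ and the sample point. For fixed $z=(s,x)$ and $t\ge s$, almost surely
$$
\pi_{t,q}\to\pi_z\ \text{ uniformly on }[t,\infty)\quad\text{as }q\downarrow\pi_z(t),\ q\in\mathbb Q. \tag{2.1}
$$
Indeed, condition on $\pi_z(t)=y$. The difference $\pi_{t,q}-\pi_z$ is nonnegative and monotone in $q>y$, and it reaches $\delta$ with probability at most $(q-y)/\delta$. In particular, $\pi_z=\pi_{t,\pi_z(t)+}$ after time $t$, and $\pi_{t,y+}=\pi_{t,y}$ almost surely for fixed $y$.

**Lemma 2.1.** *For open sets:*

*(i) $\mathcal F_{\bigcup_iU_i}=\bigvee_i\mathcal F_{U_i}$;*

*(ii) $P_UP_V=P_{U\cap V}$.*

*Proof.* (i) The field $\mathcal F_U$ increases with $U$. For the other inclusion we may assume that the family is countable. Fix $z=(s,x)\in U=\bigcup U_i$, and put $t_j=s+j/n$.

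By (2.1), the graph of $\pi_z$ over $[t_j,t_{j+1}]$ lies in $U_i$ exactly when the corresponding graphs of $\pi_{t_j,q}$ lie in a common compact subset of $U_i$ for all rational $q>\pi_z(t_j)$ close enough to $\pi_z(t_j)$. In that case it is their limit. So this event, and on it this piece of path, are measurable with respect to $\sigma(\pi_z(t_j))\vee\mathcal F_{U_i}$.

Let $T_n$ be the first $t_j$ for which the piece lies in no single $U_i$. By induction on $j$, both $T_n$ and $\pi_z(\cdot\wedge T_n)$ are $\bigvee_i\mathcal F_{U_i}$-measurable. By Lebesgue's number lemma, $\liminf T_n$ is at least the exit time from $U$. This proves (i).

(ii) First let $U,V$ be finite unions of open rectangles, and take a finite grid containing all their sides. By Theorem EF, the fields of the cells are independent. By Theorem EF and (i), each of $\mathcal F_U,\mathcal F_V,\mathcal F_{U\cap V}$ is generated by the fields of the cells in the corresponding set. The identity follows.

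For general $U,V$, take increasing unions and use (i) and martingale convergence. ∎

In particular, disjoint open sets $V_1,V_2$ have independent fields. If $f_i$ is bounded and $\mathcal F_{V_i}$-measurable, it follows that
$$
P_U(f_1f_2)=P_{(U\cap V_1)\cup(U\cap V_2)}(f_1f_2)=(P_{U\cap V_1}f_1)(P_{U\cap V_2}f_2). \tag{2.2}
$$

## 3. Two webs that agree off a compact set

Fix a nonempty compact $K$ and put $U=K^c$. We use the standard device of taking two copies $\pi,\pi'$ of the web that are conditionally independent given $\mathcal F_U$. With primes denoting functionals of the second copy, their joint law is defined by
$$
\mathbb E[fg']=\mathbb E[P_Uf\cdot P_Ug].
$$
Paths stopped on leaving $U$ are the same in both copies. Lemma 2.1(ii) and (2.2) give, respectively, the following facts for open sets.

- **(C1)** If $U\cap V\cap V'=\emptyset$, then $\mathcal F_V$ and $\mathcal F'_{V'}$ are independent.
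- **(C2)** If $V_1\cap V_2=\emptyset$, then $\mathcal F_{V_1}\vee\mathcal F'_{V_1}$ and $\mathcal F_{V_2}\vee\mathcal F'_{V_2}$ are independent.

Put
$$
X=\pi_{0,0},\qquad X'=\pi'_{0,0},\qquad \Delta=X'-X,\qquad \mathcal H_t=\mathcal F_{<t}\vee\mathcal F'_{<t}.
$$
By (2.1) and (C2), the conditional law of $(X,X')$ after time $t$, given $\mathcal H_t$, is the law of $(\pi_{t,y},\pi'_{t,y'})$ evaluated at $(y,y')=(X_t,X'_t)$. Hence $X$ and $X'$ are both Brownian motions in the filtration $(\mathcal H_t)$ and in its usual augmentation.

**Lemma 3.1.** *Almost surely:*

*(a) every excursion of $\Delta$ from $0$ begins at a time $r$ with $(r,X_r)\in K$;*

*(b) $d\langle X,X'\rangle_t=\mathbf 1\{\Delta_t=0\}\,dt$;*

*(c) $\Delta_t\ne0$ for almost every $t$ with $(t,X_t)\in\operatorname{int}K$.*

*Proof.* (a) The following two statements hold almost surely for all rational $t\ge0$.

First, if $(t,X'_t)\in U$, then $X'$ follows the path $\pi_{t,X'_t+}$ of the first web until it leaves $U$. This follows from (2.1) and the agreement of the stopped paths.

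Second, $X=\pi_{t,X_t+}$ and $\pi_{t,X'_t+}$ stay together once they meet, because given $\mathcal H_t$ they are coalescing Brownian motions.

Now suppose $\Delta_r=0$ and $(r,X_r)\in U$. Choose a rational $t\in[0,r]$ and $\delta>0$ such that the graph of $X'$ over $[t,r+\delta]$ lies in $U$. Then $\Delta=0$ on $[r,r+\delta]$, so no excursion begins at $r$.

(b), (c) By the Kunita–Watanabe inequality, $d\langle X,X'\rangle_t=\rho_t\,dt$ with $\rho$ adapted and $|\rho|\le1$. Put
$$
\gamma_h(t,y,y')=h^{-1}\,\mathbb E\big[(\pi_{t,y}(t+h)-y)(\pi'_{t,y'}(t+h)-y')\big].
$$
By Lebesgue differentiation, for almost every $t$,
$$
\gamma_h(t,X_t,X'_t)=\mathbb E\Big[h^{-1}\!\int_t^{t+h}\rho_s\,ds\ \Big|\ \mathcal H_t\Big]\longrightarrow\rho_t\quad\text{in }L^1\text{ as }h\downarrow0.
$$

Suppose that $y\ne y'$ or $(t,y)\in\operatorname{int}K$. Then $(t,y)$ and $(t,y')$ have open neighbourhoods $V,V'$ with $U\cap V\cap V'=\emptyset$. Stop the two paths on leaving $V$ and $V'$. The stopped increments are centred, and they are independent by (C1).

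The product of the increments, stopped or not, has $L^2$ norm $O(h)$. By Cauchy–Schwarz,
$$
|\gamma_h(t,y,y')|\le C\,\mathbb P(\text{one of the paths is stopped before }t+h)^{1/2}\to0 .
$$
So $\rho_t=0$ almost everywhere on $\{\Delta_t\neq0\}\cup\{(t,X_t)\in\operatorname{int}K\}$.

On the other hand, $d\langle\Delta\rangle_t=2(1-\rho_t)\,dt$, and the occupation formula gives $\int\mathbf 1\{\Delta_t=0\}\,d\langle\Delta\rangle_t=0$. So $\rho_t=1$ almost everywhere on $\{\Delta_t=0\}$. Both claims follow. ∎

Let $B$ be a standard Brownian motion and $p_t$ the density of $B_t$. Define kernels that vanish for $t\le0$ and, for $t>0$, equal
$$
u^\pm(t,x)=\frac{p_t(x)}t\,\mathbb E[(B_t\mp x)^+],\qquad v(t,x)=\frac1t\,e^{-2x^2/t}.
$$
We have $ce^{-y^2}\le\mathbb P(B_1\ge|y|+1)\le\mathbb E(B_1\mp y)^+\le1+|y|$. By scaling and a Gaussian integral,
$$
c\,v\le u^\pm\le C\,k,\qquad \int u^\pm(t,x)\,dx=(\pi t)^{-1/2}\quad(t>0). \tag{3.1}
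$$

The next proposition is the main step. It shows that the disagreement between $X$ and $X'$ is a potential of measures carried by $K$.

**Proposition 3.2.** *Fix $T>0$. There are finite measures $\nu^\pm$ on $K\cap([0,T]\times\mathbb R)$ such that $w=u^+*\nu^++u^-*\nu^-$ satisfies*
$$
\mathbb E\int_0^Tg(t,X_t)\,\mathbf 1\{\Delta_t\ne0\}\,dt=\iint g\,w\,dx\,dt \tag{3.2}
$$
*for every bounded Borel $g$ vanishing off $(0,T)\times\mathbb R$. Consequently, in this strip,*
$$
w(t,x)\le p_t(x)\ \text{ a.e.},\qquad w(t,x)=p_t(x)\ \text{ a.e. on }\operatorname{int}K. \tag{3.3}
$$

*Proof.* We count crossings, as in Lévy's construction of local time. For $\varepsilon>0$, put $\tau_0=0$ and
$$
\sigma_j=\inf\{t\ge\tau_{j-1}:|\Delta_t|=\varepsilon\},\qquad \tau_j=\inf\{t\ge\sigma_j:\Delta_t=0\}.
$$
Let $I_\varepsilon=\bigcup_j[\sigma_j,\tau_j)$ and $N_\varepsilon=\#\{j:\sigma_j\le T\}$. Define
$$
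\nu^\pm_\varepsilon=\varepsilon\sum_j\mathbb P\big(\sigma_j\le T,\ \Delta_{\sigma_j}=\pm\varepsilon,\ (\sigma_j,X_{\sigma_j})\in\cdot\,\big).
$$

*Step 1: compactness.* We have
$$
\int_0^T\mathbf 1_{I_\varepsilon}\operatorname{sgn}(\Delta)\,d\Delta=|\Delta_T|\,\mathbf 1_{I_\varepsilon}(T)-\varepsilon N_\varepsilon .
$$
Hence $\|\varepsilon N_\varepsilon\|_2\le2\sqrt{2T}$, and the masses of $\nu_\varepsilon^\pm$ are bounded.

Each $\sigma_j\le T$ is the first time at which some excursion of $|\Delta|$ reaches $\varepsilon$. Given $\delta>0$, only finitely many excursions starting before $T$ last longer than $\delta$. For small $\varepsilon$, each of these reaches $\varepsilon$ within time $\delta$. So the largest delay between a time $\sigma_j\le T$ and the start of its excursion tends to zero.

By Lemma 3.1(a) and the continuity of $X$,
$$
\max_{j\le N_\varepsilon}\operatorname{dist}\big((\sigma_j,X_{\sigma_j}),K\big)\to0\quad\text{almost surely}.
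$$
By the $L^2$ bound and Cauchy–Schwarz, the mass of $\nu^\pm_\varepsilon$ outside any neighbourhood of $K$ tends to zero. Along a subsequence, $\nu^\pm_\varepsilon$ therefore converges weakly to a measure $\nu^\pm$ on $K\cap([0,T]\times\mathbb R)$.

*Step 2: one excursion.* By Lemma 3.1(b) and Lévy's characterization, given the past at $\sigma_j<\infty$, the pair $(X,X')$ on $[\sigma_j,\tau_j]$ is a planar Brownian motion stopped on the diagonal. The reflection principle gives
$$
\mathbb E\int_0^Tg(t,X_t)\,\mathbf 1_{I_\varepsilon}(t)\,dt=\sum_\pm\int\nu_\varepsilon^\pm(dz)\int_{(0,T)\times\mathbb R}u_\varepsilon^\pm(z')\,g(z+z')\,dz'. \tag{3.4}
$$
Here $u_\varepsilon^-(t,x)=u_\varepsilon^+(t,-x)$ and, with $\Psi_t(x)=\int_x^\infty p_t$,
$$
\begin{aligned}
u_\varepsilon^+(t,x)&=\frac1\varepsilon\int_x^\infty\big[p_t(x)p_t(x'-\varepsilon)-p_t(x-\varepsilon)p_t(x')\big]\,dx'\\
&=p_t(x)\frac{\Psi_t(x-\varepsilon)-\Psi_t(x)}\varepsilon+\Psi_t(x)\frac{p_t(x)-p_t(x-\varepsilon)}\varepsilon .
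\end{aligned}
$$
For each $t>0$, this converges in $L^1(dx)$ to $p_t^2+\Psi_t\,\partial_xp_t=u^+(t,\cdot)$. Its $L^1(dx)$ norm is at most $Ct^{-1/2}$. So $u_\varepsilon^\pm\to u^\pm$ in $L^1((0,T)\times\mathbb R)$.

*Step 3: the limit.* The inner integral in (3.4) now converges uniformly in $z$. Its limit is bounded and continuous, being a convolution of an integrable function with a bounded one. Also
$$
\{t:|\Delta_t|\ge\varepsilon\}\subset I_\varepsilon\subset\{t:\Delta_t\ne0\}.
$$
Passing to the limit in (3.4) gives (3.2). Since $X_t$ has density $p_t$, (3.3) follows from (3.2) and Lemma 3.1(c). ∎

## 4. Proofs of Theorems 1 and 2

Write $|\nu|$ for the total mass of $\nu$.

**Lemma 4.1.** *Let $\mu,\nu$ be finite measures with compact support.*

*(i) $\mathcal E(\mu,\nu)^2\le\mathcal E(\mu)\,\mathcal E(\nu)$, and $\mathcal E(\mu*\eta)\le\mathcal E(\mu)$ for every probability measure $\eta$.*

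*(ii) If $v*\nu\le A$ almost everywhere in a neighbourhood of $\operatorname{supp}\nu$, then $\mathcal E(\nu)\le CA|\nu|$ for an absolute constant $C$.*

*Proof.* Write $k(t,x)=\int_0^\infty e^{-\lambda(|t|+x^2)}\,d\lambda$. Each integrand has a positive integrable Fourier transform, so it is positive definite. This gives the first inequality in (i). By Tonelli's theorem,
$$
\mathcal E(\mu)=\frac1{4\pi^2}\int\hat k\,|\hat\mu|^2,\qquad 
\hat k(\omega,\xi):=\int_0^\infty\frac{2\lambda}{\lambda^2+\omega^2}\sqrt{\frac\pi\lambda}\;e^{-\xi^2/(4\lambda)}\,d\lambda .
$$
The second inequality follows from $|\hat\eta|\le1$.

Dropping either the exponential or the term $\omega^2$ in the last integral gives
$$
\hat k(\omega,\xi)\le C\min(|\omega|^{-1/2},|\xi|^{-1})\le C'(|\omega|+\xi^2)^{-1/2}. \tag{4.1}
$$
For $\lambda>0$, the function $v_\lambda=e^{-\lambda t}v$ is integrable, and
$$
\hat v_\lambda(\omega,\xi)=\frac\pi{\sqrt2}\Big(\lambda+\frac{\xi^2}8+i\omega\Big)^{-1/2},\qquad \operatorname{Re}\hat v_\lambda\ge c\,(\lambda+\xi^2+|\omega|)^{-1/2}.
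$$
Let $\eta$ be a smooth probability density supported close enough to the origin. Then $v*\nu*\eta\le A$ on the support of $\nu*\eta$. By Plancherel's theorem,
$$
A|\nu|\ge\int(v_\lambda*\nu*\eta)\,(\nu*\eta)\ge c\int\frac{|\hat\nu|^2\,|\hat\eta|^2}{(\lambda+\xi^2+|\omega|)^{1/2}}\,d\omega\,d\xi .
$$
Let $\eta\to\delta_0$ and $\lambda\to0$. Fatou's lemma and (4.1) give (ii). ∎

**Proof of Theorem 2.** We may assume $K\neq\emptyset$. Put $\mathcal V(K)=\mathbb E\operatorname{Var}(X_T\mid\mathcal F_{K^c})$ and $\nu=\nu^++\nu^-$. By Lemma 3.1(b), (3.2) and (3.1),
$$
\mathcal V(K)=\tfrac12\mathbb E\Delta_T^2=\int_0^T\mathbb P(\Delta_t\ne0)\,dt=\frac2{\sqrt\pi}\int\sqrt{T-s}\;\nu(ds\,dy).
$$
Since $b<T$, it follows that $\mathcal V(K)$ is comparable to $|\nu|$.

*Upper bound.* By (3.1) and (3.3), $v*\nu\le C$ almost everywhere on $(a/2,T)\times\mathbb R$. Lemma 4.1(ii) gives
$$
\mathcal E(\nu)\le C|\nu|. \tag{4.2}
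$$
If $\nu\neq0$, then $\operatorname{Cap}(K)\ge|\nu|^2/\mathcal E(\nu)\ge c|\nu|$. This proves the upper bound.

*Lower bound.* Let $\mu$ be a probability measure on $K$ of finite energy. Let $K_n$ be the closed $1/n$-neighbourhood of $K$, and let $\nu_n,w_n$ be the corresponding objects. For large $n$, the estimates above apply to $K_n$ with constants depending only on $a,b,T,M$.

Mollify $\mu$ to obtain an absolutely continuous probability measure $\mu_n$ carried by $\operatorname{int}K_n$. The function $p_t(x)$ is bounded below on $K_n$. By (3.3), (3.1), Lemma 4.1(i) and (4.2),
$$
c\le\int p_t(x)\,\mu_n(dt\,dx)=\int w_n\,d\mu_n\le C\,\mathcal E(\nu_n,\mu_n)\le C'\,|\nu_n|^{1/2}\,\mathcal E(\mu)^{1/2}.
$$
So $\mathcal V(K_n)\ge c'/\mathcal E(\mu)$. Since $K_n^c\uparrow K^c$, Lemma 2.1(i) and martingale convergence give $\mathcal V(K_n)\to\mathcal V(K)$. Take the supremum over $\mu$. ∎

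**Proof of Theorem 1.** We first prove (a) for compact $K$. If $\operatorname{Cap}(K)>0$, translate $K$ to positive times. Theorem 2 then shows that $\mathcal F_{K^c}\ne\mathcal F$.

Suppose $\operatorname{Cap}(K)=0$. Fix $z=(s,x)$, and take any $T>s$ later than all points of $K$. Put $V_n=(s+1/n,\infty)\times\mathbb R$. By Theorem 2, translated to $z$, the variable $\pi_z(T)$ is measurable with respect to the field of $(K\cap\overline{V_n})^c$. Lemma 2.1(ii) then gives
$$
P_{V_n}\pi_z(T)=P_{V_n\setminus K}\,\pi_z(T).
$$
The right side is $\mathcal F_{K^c}$-measurable, and the left side tends to $\pi_z(T)$. So $\pi_z(T)$ is $\mathcal F_{K^c}$-measurable.

For $s<r<T$, we have $\pi_z(r)=P_{<r}\,\pi_z(T)$, and $P_{<r}$ commutes with $P_{K^c}$. Hence the whole path $\pi_z$ is $\mathcal F_{K^c}$-measurable. Thus $\mathcal F_{K^c}=\mathcal F$.

Now suppose that $U\setminus V$ is polar. Let $R$ be a bounded open rectangle with $\overline R\subset U$. The compact set $K=\overline R\setminus V$ has capacity zero, so
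$$
P_R=P_RP_{K^c}=P_{R\cap V}.
$$
Hence $\mathcal F_R\subset\mathcal F_V$. Such rectangles cover $U$, so $\mathcal F_U\subset\mathcal F_V$ by Lemma 2.1(i).

Conversely, suppose $\mathcal F_U\subset\mathcal F_V$, and let $K\subset U\setminus V$ be compact. Then
$$
\mathcal F=\mathcal F_{K^c}\vee\mathcal F_U\subset\mathcal F_{K^c}\vee\mathcal F_V=\mathcal F_{K^c},
$$
so $\operatorname{Cap}(K)=0$. This proves the equivalence, and (a) is a special case.

Part (b) follows from (a) with $K=\partial A$, together with Lemma 2.1. For (c), the boundary of a union or intersection of $A$ and $B$ lies in $\partial A\cup\partial B$. So does $\operatorname{int}(A\cup B)\setminus(\operatorname{int}A\cup\operatorname{int}B)$. Rectangles belong to $\mathfrak B$ by (b) and Theorem EF. ∎

## 5. Proof of Proposition 3

For a compactly supported probability measure $\mu$, put
$$
\Pi_\mu(h)=(\mu\times\mu)\{|t-t'|+|x-x'|^2\le h\}.
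$$
Then
$$
\mathcal E(\mu)=\int_0^\infty\Pi_\mu(h)\,h^{-2}\,dh. \tag{5.1}
$$

**(i)** For $|z|\le1$ we have $k(z)\ge1/(2|z|)$. So a measure of finite energy has finite Riesz $1$-energy. Such a measure gives no mass to sets of finite length [M, Theorem 8.7].

A bounded piece of a $\frac12$-Hölder graph is covered by $O(1/h)$ boxes of size $h\times\sqrt h$, for $h<1$. If $\mu$ is carried by that piece, Cauchy–Schwarz gives $\Pi_\mu(2h)\ge ch$. So (5.1) diverges.

**(ii)** By Frostman's lemma [M, Theorem 8.8], the set carries a compactly supported probability measure giving mass at most $Ch^\gamma$ to every disc of radius $h$, for some $\gamma>3/2$. For $h<1$, the set $\{|t|+x^2\le h\}$ is covered by $O(h^{-1/2})$ such discs. Hence $\Pi_\mu(h)\le Ch^{\gamma-1/2}$, and (5.1) converges.

**(iii)** We have $\int_0^1(t+x^2)^{-1}dt=\log(1+x^{-2})$. So if a probability measure $m$ on $F$ has finite logarithmic energy, then $\mathrm{Leb}_{[0,1]}\times m$ has finite energy.

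Conversely, let $\mu$ be a compactly supported probability measure of finite energy on $\mathbb R\times F$, with spatial marginal $m$. For $h<1$, divide space into intervals $I$ of length $\sqrt h$ and time into intervals $J$ of length $h$. By Cauchy–Schwarz,
$$
(m\times m)\{|x-x'|\le\sqrt h\}\le3\sum_Im(I)^2\le\frac Ch\sum_{I,J}\mu(J\times I)^2\le\frac Ch\,\Pi_\mu(2h).
$$
Integrating against $dh/h$ on $(0,1)$ shows that $m$ has finite logarithmic energy.

**(iv)** The function $W_\alpha$ is $\alpha$-Hölder. Shen [S] proved that the graph of $\sum_n\lambda^n\cos(2\pi b^nt)$ has dimension $2+\log\lambda/\log b$ for every integer $b\ge2$ and every $\lambda\in(1/b,1)$. So the graph of $W_\alpha$ has dimension $2-\alpha$. Apply (i) and (ii).

**(v)** Let $b_j(t)$ be the $j$th binary digit of $t\in[0,1)$, and put
$$
g_0(t)=\sum_{n\ge1}2^{-n^2}b_{n^3}(t).
$$
For each $n$, the range $F$ of $g_0$ is covered by $2^n$ intervals of length $2^{-n^2}$. So $[0,1]\times F$ has dimension $1$.

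Let $\mu$ be the image of Lebesgue measure under $t\mapsto(t,g_0(t))$. The pairs $(s,t)$ with $2^{-j-1}<|s-t|\le2^{-j}$ lie in at most $3\cdot2^j$ dyadic squares of side $2^{-j}$. On each square, the digits of $s$ and $t$ beyond position $j$ are independent fair bits.

If $b_{n^3}(s)\ne b_{n^3}(t)$ for some $n\le\sqrt j/2$, then considering the first such $n$ gives $|g_0(s)-g_0(t)|\ge\frac12\,2^{-j/4}$. The proportion of each square on which there is no such $n$ is at most $2^{1+j^{1/3}-\sqrt j/2}$. Therefore
$$
\mathcal E(\mu)\le C\sum_{j\ge0}\Big(2^{-j/2}+2^{\,j^{1/3}-\sqrt j/2}\Big)<\infty .
$$
By Lusin's theorem, the restriction of $g_0$ to some compact set $E$ of positive measure is continuous. Extend this restriction linearly across the bounded gaps of $E$, and as a constant on each unbounded gap. The resulting graph has positive $\mu$-measure, so it is not polar. It lies in the union of $[0,1]\times F$ and countably many segments, so it has dimension $1$.

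**(vi)** Choose finite unions $B_n$ of bounded open rectangles with $\overline{B_n}\subset D^-$ and $B_n\uparrow D^-$. Then $A_n=\mathbb R^2\setminus\overline{B_n}$ is a finite union of open rectangles containing $\overline{D^+}$. For $h>0$, put $D_h=\{(t,x):x>g(t)-h\}$.

Let $f\in L^2(\mathcal A^+)$. Since $f=P_{A_n}f$, Lemma 2.1(ii) gives
$$
P_{D_h\cup B_n}f=P_{D_h\cap A_n}f\in L^2(\mathcal F_{D_h}).
$$
As $D_h\cup B_n\uparrow\mathbb R^2$, we obtain $f=P_{D_h}f$. The set $D_h$ is a translate of $D^+$, so $P_{D_h}\to P_{D^+}$ strongly as $h\to0$. Hence $\mathcal A^+\subset\mathcal F_{D^+}$.

Similarly $\mathcal A^-\subset\mathcal F_{D^-}$. Theorem 1(b) completes the proof. ∎

## 6. Proof of Theorem 4

We follow the projective-limit scheme of Tsirelson and Vershik [TV, §5], in which each random field is a nonlinear function of local averages of a finer one. We use complex fields and the function
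$$
\varphi(y)=\frac{y^2}{1+|y|^2},\qquad y\in\mathbb C .
$$
It satisfies $|\varphi|<1$, has bounded real derivatives of first and second order, and obeys
$$
\varphi(e^{i\theta}y)=e^{2i\theta}\varphi(y).
$$
This identity keeps the law of every field symmetric, while making each field an *even* function of the next. That combination will eliminate the first chaos.

In this section, $B(x,r)$ is a closed ball in $\mathbb R^d$ and $\beta=|B(0,1)|$.

### 6.1 One step

Call a continuous random field $Z:\mathbb R^d\to\mathbb C$ with $|Z|\le1$ *admissible* if:

- its law is invariant under isometries of $\mathbb R^d$ and under multiplication by each $e^{i\theta}$;
- its restrictions to any two sets at distance greater than $4$ are independent.

For such a field, $\mathbb EZ(x)=0$ and $\mathbb E[Z(x)Z(y)]=0$. Put
$$
\sigma^2(Z)=\int_{|x|\le4}\mathbb E\big[Z(0)\overline{Z(x)}\big]\,dx .
$$

Let $W$ be standard complex white noise, and let $G$ be a continuous version of $x\mapsto\beta^{-1/2}W(B(x,1))$. Its covariance is
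$$
\kappa(x)=\beta^{-1}|B(0,1)\cap B(x,1)|\ge0 .
$$
The field $Z_*=\varphi(G)$ is admissible. By Mehler's formula, its covariance is $\sum_{j\ge1}\|\varphi_j\|^2\kappa(x)^j$, where $\varphi_j$ is the Hermite component of $\varphi$ of degree $j$. Hence $s_*:=\sigma^2(Z_*)>0$.

For admissible $Z$ with $\sigma^2(Z)\ge s_*/2$, and for $L\ge2$, define
$$
Y(x)=\big(\beta\sigma^2(Z)L^d\big)^{-1/2}\int_{B(Lx,L)}Z(y)\,dy,\qquad \mathcal R_LZ=\varphi(Y).
$$
The field $\mathcal R_LZ$ is admissible. For the independence condition, note that $4L-2L\ge4$.

**Lemma 6.1.** *There is $L_0=L_0(d)\ge2$ such that $\sigma^2(\mathcal R_LZ)\ge s_*/2$ for all $L\ge L_0$ and all admissible $Z$ with $\sigma^2(Z)\ge s_*/2$.*

*Proof.* Take any sequence of such pairs $(Z,L)$ with $L\to\infty$, and fix $x$. We have $\mathbb E[Y(x)Y(y)]=0$ for all $y$. Since $\kappa$ is Lipschitz,
$$
\mathbb E\big[Y(0)\overline{Y(x)}\big]=\frac1{\sigma^2(Z)}\int_{|h|\le4}\mathbb E\big[Z(0)\overline{Z(h)}\big]\,\kappa(x-h/L)\,dh=\kappa(x)+O(1/L).
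$$

A real linear functional of $(Y(0),Y(x))$ is a sum, over $O(L^d)$ unit cubes, of centred variables of size $O(L^{-d/2})$. A joint cumulant of $j$ of these variables vanishes unless their cubes form a cluster connected by gaps of length at most $4$. There are $O_j(L^d)$ such tuples. So the $j$th cumulant of the sum is $O_j(L^{d-jd/2})$, which tends to zero for $j\ge3$.

Thus $(Y(0),Y(x))$ converges in law to $(G(0),G(x))$. Bounded convergence on $\{|x|\le4\}$ gives $\sigma^2(\mathcal R_LZ)\to s_*$. Since the sequence was arbitrary, the lemma follows. ∎

### 6.2 The limit

Put $r_n=L_0^{-5^n}$ for $n\ge0$. Then $r_{n+1}=r_n^5$ and $r_n/r_{n+1}\ge L_0$. In particular,
$$
B(y,2r_{n+1})\subset B(x,2r_n)\quad\text{whenever }|y-x|\le r_n. \tag{6.1}
$$

For each $N$, put $Z^N_N=Z_*$ and $Z_n^N=\mathcal R_{r_n/r_{n+1}}Z^N_{n+1}$ for $n<N$. Lemma 6.1 permits this iteration. Put $\xi^N_n(x)=Z_n^N(x/r_n)$ for $n\le N$, and $\xi_n^N=0$ for $n>N$. Suppressing the superscript, for $n<N$ we have
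$$
\xi_n(x)=\varphi\Big(c_n\int_{B(x,r_n)}\xi_{n+1}(y)\,dy\Big),\qquad 0\le c_n\le a_*\,(r_nr_{n+1})^{-d/2}. \tag{6.2}
$$
Here $c_n=c_n^N$ is deterministic and $a_*=(\beta s_*/2)^{-1/2}$.

By (6.2), the fields $\xi_n^N$, $N>n$, have a deterministic Lipschitz bound that is independent of $N$. So the laws of $(\xi_n^N)_{n\ge0}$ are tight on $\Omega=C(\mathbb R^d,\mathbb C)^{\mathbb N}$, with the product of the local uniform topologies.

Pass to a subsequence along which these laws and all the constants $c_n^N$ converge. The limit $(\xi_n)$ satisfies (6.2) for every $n$. Its law is invariant under the isometries of $\mathbb R^d$, which act continuously on $\Omega$. The law of each $\xi_n$ is invariant under multiplication by $e^{i\theta}$. Moreover, $\xi_0(0)$ is centred and $\mathbb E|\xi_0(0)|^2\ge s_*/(2\beta4^d)$, so the limit is nontrivial.

For open $U$, define
$$
\mathcal G_U=\sigma\big(\xi_n(x):\ n\ge0,\ B(x,2r_n)\subset U\big).
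$$
These fields are covariant under isometries, and $\mathcal G_{\mathbb R^d}$ is the full σ-field.

Disjoint open sets have independent fields. Indeed, by (6.1), $\xi_n^N(x)$ depends only on the rescaled white noise in $B(x,2r_n)$, and independence passes to weak limits.

We also have
$$
\mathcal G_{\bigcup_iU_i}=\bigvee_i\mathcal G_{U_i}. \tag{6.3}
$$
To see this, suppose $B(x,2r_n)\subset\bigcup_i U_i$. By (6.1) and (6.2), for $m>n$ the variable $\xi_n(x)$ is a function of the values $\xi_m(y)$ with $B(y,2r_m)\subset B(x,2r_n)$. For large $m$, each of these small balls lies in some $U_i$, by Lebesgue's number lemma.

### 6.3 Factorization

**Lemma 6.2.** *If $K$ is closed and has Hausdorff dimension less than $d$, then $\mathcal G_{U\setminus K}=\mathcal G_U$ for every open $U$.*

*Proof.* Fix $n,x$ with $B(x,2r_n)\subset U$. We approximate $\xi_n(x)$ in $L^2$ by $\mathcal G_{U\setminus K}$-measurable variables. We may assume that $K$ meets $B(x,2r_n)$.

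Choose $\delta>0$ with $\dim K<d-\delta$, and let $\varepsilon>0$. Cover $K\cap B(x,2r_n)$ by finitely many balls $B(x_i,\rho_i)$ with
$$
0<\rho_i<r_n,\qquad \sum_i\rho_i^{d-\delta}<\varepsilon .
$$
Define $m_i>n$ by $r_{m_i}\le\rho_i<r_{m_i-1}$. Put $m=\max_i m_i$ and
$$
E_j=\bigcup_{i:\,m_i=j}B(x_i,3\rho_i).
$$
In particular $E_n=\emptyset$. Erase the set $E_j$ at level $j$ by defining
$$
\tilde\xi_m=\mathbf 1_{E_m^c}\,\xi_m,\qquad 
\tilde\xi_j(y)=\mathbf 1_{E_j^c}(y)\,\varphi\Big(c_j\int_{B(y,r_j)}\tilde\xi_{j+1}\Big)\quad(n\le j<m).
$$

*Measurability.* The variable $\tilde\xi_n(x)$ uses only the values $\xi_m(y_m)$ at the ends of chains $x=y_n,\dots,y_m$ with $|y_{j+1}-y_j|\le r_j$ and $y_j\notin E_j$. Along such a chain, the balls $B(y_j,2r_j)$ decrease, by (6.1).

For $j=m_i$, we have $|y_j-x_i|>3\rho_i\ge\rho_i+2r_j$. So $B(y_j,2r_j)$ misses $B(x_i,\rho_i)$. It follows that $B(y_m,2r_m)\subset U\setminus K$. Hence $\tilde\xi_n(x)$ is $\mathcal G_{U\setminus K}$-measurable.

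*The error.* Put $\eta_j=\xi_j-\tilde\xi_j$ and $e_j(y)=\mathbb E|\eta_j(y)|^2$. Multiplying $\xi_m$ by $e^{i\theta}$ multiplies $\eta_j$ by $e^{i2^{m-j}\theta}$. Therefore $\eta_j$ is centred.

By (6.1), $\eta_j(y)$ and $\eta_j(y')$ are independent when $|y-y'|>4r_j$. Bounding the remaining covariances by $(e_j(y)+e_j(y'))/2$, and applying this at level $j+1$, gives
$$
\mathbb E\Big|\int_{B(y,r_j)}\eta_{j+1}\Big|^2\le\beta(4r_{j+1})^d\int_{B(y,r_j)}e_{j+1}.
$$
Now use the Lipschitz property of $\varphi$ and the bound on $c_j$ in (6.2). For a constant $\Lambda=\Lambda(d)\ge1$,
$$
e_m\le\mathbf 1_{E_m},\qquad e_j(y)\le\mathbf 1_{E_j}(y)+\frac\Lambda{\beta r_j^d}\int_{B(y,r_j)}e_{j+1}.
$$
Integrating gives $\int e_j\le|E_j|+\Lambda\int e_{j+1}$. Iterate this for $j>n$, and use the pointwise bound at $j=n$. We obtain
$$
e_n(x)\le3^dr_n^{-d}\sum_i\Lambda^{m_i}\rho_i^d .
$$
Since $\sup_{j\ge1}\Lambda^jr_{j-1}^\delta<\infty$ and $\rho_i<r_{m_i-1}$, we have $\Lambda^{m_i}\le C\rho_i^{-\delta}$, with $C$ independent of the cover. So $e_n(x)\le C'r_n^{-d}\varepsilon$, and $\varepsilon$ was arbitrary. ∎

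Taking $K$ to be a hyperplane and using (6.3), we conclude that the fields $\mathcal G_R$ form a noise over $\mathbb R^d$.

### 6.4 Blackness

We use Tsirelson's criterion [T1]: the variances of the conditional expectations on small cells should sum to $o(1)$. The short deduction of blackness from this is included at the end.

Let
$$
f=F(\xi_n(x_1),\dots,\xi_n(x_l)),
$$
where $F$ is a real polynomial in the real and imaginary parts of its arguments. Such variables are dense in $L^2$, because the fields $\xi_n$ are bounded and continuous and $\sigma(\xi_n)$ increases with $n$. Constants below may depend on $f$ and $d$, but not on $m$.

**Lemma 6.3.** *For $m>n$ and every open cube $S$ of side $r_m$,*
$$
\operatorname{Var}\big(\mathbb E[f\mid\mathcal G_S]\big)\le C^m\,r_{m-1}^{-4d}\,r_m^{2d}.
$$

*Proof.* Iterating (6.2) gives $f=\Gamma(\xi_m)$, where the functional $\Gamma$ is defined on all bounded measurable functions $\zeta:\mathbb R^d\to\mathbb C$. Since $\varphi$ is even, $\Gamma$ is even. Its real directional derivatives therefore satisfy
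$$
D\Gamma(-\zeta)[h]=-D\Gamma(\zeta)[h]. \tag{6.4}
$$

We next bound the second derivative. Take bounded $h,h'$ with $\|h\|_1=\|h'\|_1=1$. Let $\zeta_j$ be the field at level $j$ produced by (6.2) from the input $\zeta_m=\zeta$.

The linear map $\zeta\mapsto c_j\int_{B(\cdot,r_j)}\zeta$ has norm at most $a_*(r_jr_{j+1})^{-d/2}$ from $L^1$ to $L^\infty$. It has norm at most $a_*\beta(r_j/r_{j+1})^{d/2}$ from $L^\infty$ to $L^\infty$. By the chain rule and downward induction, the derivatives of $\zeta_j$ along $h$ and $h'$ are uniformly bounded by $b_j$, and the mixed second derivative is bounded by $b_j^2$, where
$$
b_{m-1}=C(r_{m-1}r_m)^{-d/2},\qquad b_j=C(r_j/r_{j+1})^{d/2}\,b_{j+1}.
$$
The product telescopes to give $b_n\le C^mr_{m-1}^{-d}r_m^{-d/2}$. Hence, for all bounded integrable $h,h'$,
$$
|D^2\Gamma(\zeta)[h,h']|\le C^m\,r_{m-1}^{-2d}\,r_m^{-d}\,\|h\|_1\|h'\|_1. \tag{6.5}
$$

Write $\xi_m=\zeta^0+\zeta^1+\zeta^2$, where the three terms are the restrictions of $\xi_m$ to the sets on which $\operatorname{dist}(\cdot,S)$ lies in $[0,2r_m]$, $(2r_m,7r_m]$ and $(7r_m,\infty)$, respectively. Then $\|\zeta^0\|_1+\|\zeta^1\|_1\le Cr_m^d$. By Taylor's formula and (6.5),
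$$
\big|f-\Gamma(\zeta^1+\zeta^2)-D\Gamma(\zeta^2)[\zeta^0]\big|\le C^m\,r_{m-1}^{-2d}\,r_m^{d}. \tag{6.6}
$$

The field $\zeta^1+\zeta^2$ is $\mathcal G_{\mathbb R^d\setminus\overline S}$-measurable. So $\mathbb E[\Gamma(\zeta^1+\zeta^2)\mid\mathcal G_S]$ is constant.

Both $\zeta^0$ and $\mathcal G_S$ are measurable with respect to the σ-field of $\{\operatorname{dist}(\cdot,S)<5r_m\}$. The field $\zeta^2$ is measurable with respect to that of $\{\operatorname{dist}(\cdot,S)>5r_m\}$. So $\zeta^2$ is independent of $\sigma(\zeta^0)\vee\mathcal G_S$. It also has the same law as $-\zeta^2$. By (6.4),
$$
\mathbb E\big[D\Gamma(\zeta^2)[\zeta^0]\mid\mathcal G_S\big]=0 .
$$
Thus $\mathbb E[f\mid\mathcal G_S]$ differs from a constant by at most the right side of (6.6). Squaring proves the lemma. ∎

Take a finite grid with $O(r_m^{-d})$ bounded cells, all cubes of side $r_m$, whose closures cover a neighbourhood of $\bigcup_iB(x_i,2r_n)$. The field of each unbounded cell is independent of $f$. By Lemma 6.3 and $r_m=r_{m-1}^5$,
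$$
\sum_S\operatorname{Var}\big(\mathbb E[f\mid\mathcal G_S]\big)\le C^m\,r_{m-1}^{-4d}\,r_m^d=C^m\,r_{m-1}^d\longrightarrow0 .
$$

Let $\psi$ belong to the first chaos. Taking expectations in its defining identity shows that $\mathbb E\psi=0$. So $\psi$ is the orthogonal sum of the centred variables $\mathbb E[\psi\mid\mathcal G_S]$. By Cauchy–Schwarz,
$$
|\mathbb E[\psi f]|\le\|\psi\|_2\Big(\sum_S\operatorname{Var}\big(\mathbb E[f\mid\mathcal G_S]\big)\Big)^{1/2}\longrightarrow0 .
$$
Hence $\psi$ is orthogonal to a dense subset of $L^2$, so $\psi=0$. The noise is black, and Theorem 4 is proved. ∎
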